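# A polynomial bound for the localization length of the Anderson model on a strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the localization length of the Anderson model on a strip of width $W$ is at most $C\lambda^{-3}W^2\log^7(3W/\lambda)$, at every energy and every coupling $0<\lambda\le1$. The single-site density is assumed bounded and almost everywhere continuous, with a finite moment of some positive order. This includes the uniform and Gaussian laws. A polynomial bound has been conjectured, and the best previous bound, due to Bourgain, is exponential in $W$. For Cauchy disorder we obtain the conjectured linear bound.

## 1. Introduction

Let $\Gamma$ be a connected graph with $W$ vertices, and let $D\ge2$ bound the degrees of the product graph $\mathbb Z\times\Gamma$. The usual strip is $\Gamma=\{1,\dots,W\}$, with $D=4$. The Anderson Hamiltonian is
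$$H=A+V,\qquad V_x=\lambda\omega_x ,$$
where $A$ is the adjacency operator and the $\omega_x$ are i.i.d. with density $p$.

We call $\{n\}\times\Gamma$ *column $n$*, and write $x_1$ for the column of a site $x$. A *box* $\Lambda$ is a finite union of consecutive columns, and $G_\Lambda=(H_\Lambda-E)^{-1}$ is the Green function of the restriction of $H$ to $\Lambda$.

The transfer matrices are
$$T_n=\begin{pmatrix}E-A_\Gamma-V|_{\{n\}\times\Gamma}&-1\\ 1&0\end{pmatrix}.$$
Their smallest nonnegative Lyapunov exponent is the almost sure limit
$$\gamma_W(E)=\lim_{L\to\infty}L^{-1}\log s_W(T_L\cdots T_1),$$
where $s_W$ is the $W$-th largest singular value. The localization length is $1/\gamma_W(E)$.

### Previous results

Positivity of $\gamma_W$ and localization on strips are classical [GM, KLS], but those proofs give no bound in terms of $W$. Following Thouless [T], one expects $\gamma_W\ge c/W$; see also [BGV2]. Even a polynomial bound has remained open, and it is listed as a conjecture in [D1]. To my knowledge, the best quantitative results are the following.

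- Bourgain [B] proved $1/\gamma_W\le\exp(CW(\log W)^C)$ for bounded densities.
- Binder, Goldstein and Voda [BGV1] obtained $\exp(CW^2)$ by another method. In [BGV2] they bounded the *sum* of the nonnegative exponents below by $c_\varepsilon W^{-\varepsilon}$.
- Schulz-Baldes [SB1] proved $\gamma_W\ge\lambda^2/(8W)+O(\lambda^3)$ at non-resonant energies, without control of the error in $W$.

Polynomial bounds are known when each column carries a full random $W\times W$ matrix [Sc, D1, D2, Y]. The Anderson model has only $W$ random variables per column. The preprint [O] asserts pure point spectrum on $\mathbb Z^2$ for uniform disorder, but states no bound on the localization length.

### New results

We assume:

**(H)** The density $p$ is bounded and continuous at Lebesgue-almost every point, and $\int|v|^\alpha p(v)\,dv<\infty$ for some $\alpha\in(0,\frac12]$.

**Theorem 1.** *Assume (H). There is $C=C(p,\alpha,D)$ such that the following holds for all $W\ge1$ and $0<\lambda\le1$, with*
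$$\xi=C\lambda^{-3}W^2\log^7(3W/\lambda).$$

*(a) For every $E\in\mathbb R$, every box $\Lambda$ and all $x,y\in\Lambda$,*
$$\mathbb E|G_\Lambda(x,y)|^{1/2}\le C\lambda^{-1/2}e^{-|x_1-y_1|/\xi}.$$

*(b) For every $E\in\mathbb R$, $\gamma_W(E)\ge1/\xi$.*

*(c) Let $P_E$ denote the eigenprojections of $H_\Lambda$. For every bounded interval $I$ there is $C_I=C(I,p,\alpha,D)$ such that*
$$\mathbb E\sum_{E\in I}|P_E(x,y)|\le C_I\lambda^{-1}e^{-|x_1-y_1|/\xi}.$$

Part (c) is dynamical localization on the scale $\xi$. Any fixed coupling $\lambda>1$ is covered by rescaling $p$.

**Theorem 2.** *On a finite connected graph with degrees at most $D$, let $V_x=b_x+\lambda\omega_x$. Here the $b_x$ are arbitrary real numbers, $\lambda>0$, and the $\omega_x$ are independent standard Cauchy variables. Fix a site $o$, and let $N_j$ be the number of sites at distance $2j-1$ or $2j$ from $o$. Then for all $E$ and $y$,*
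$$\mathbb E|G(o,y)|^{1/2}\le 6\lambda^{-1/2}\exp\Big(-\frac{\lambda^2}{72(2\lambda+D)^2}\sum_{1\le j<\operatorname{dist}(o,y)/2}\frac1{N_j}\Big).$$
*In particular, on the strip with i.i.d. Cauchy disorder,*
$$\gamma_W(E)\ge\frac{\lambda^2}{288(2\lambda+D)^2\,W}.$$

Theorem 1 proves the polynomial conjecture under (H), and Theorem 2 proves the linear conjecture for Cauchy disorder. I do not obtain the linear bound under (H). I also do not treat singular laws, or the bounded densities outside (H) that are allowed in [B].

### Method and credits

The method resembles Schulz-Baldes's treatment of second degree anomalies [SB2]. There, random Möbius maps give centred kicks to a phase on the circle. One passes to a coordinate adapted to the law of the phase and reads off the Lyapunov exponent at second order in the kicks. That paper also suggests that a good choice of basis might make positivity evident.

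Here we work on the circle $\mathbb R\cup\{\infty\}$ in which one diagonal entry $X=G(o,o)$ takes its values. Revealing a block of potentials gives a kick to the conditional law of $X$. The kick is centred at any coupling, because conditional laws form a martingale. We use the Möbius coordinate in which the first Fourier coefficient of the current law vanishes. The variance of the kick to this coefficient bounds the decay rate from below (Section 3).

The main work is to bound this variance from below. We add a small absorption $-i\eta$ in the block and prove three facts (Section 5).

1. With absorption, $X$ must fluctuate, by the Ward identity and a Gaussian integration by parts.
2. The absorption screens everything beyond the block, so averaging over that region preserves the fluctuation.
3. If the block is somewhat longer than $W$, the absorption can be removed by subharmonicity.

Each block, of length about $W$, then contributes a decay of about $1/W$.

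Several ingredients have precedents. Fractional moments are from [AM], and the passage from (a) to (c) is standard [ASFH]. Deducing localization from fluctuations goes back to Aizenman and Schenker [Sc]. Lemma 4 is a Combes–Thomas type estimate [CT]. Malliavin calculus was used for block models in [D2]. The equivalence of Cauchy disorder and absorption is due to Lloyd [L], and a martingale interpolation of that model is studied in [Sa]. Absorbers, shifts of the potential and subharmonicity also appear in [O].

## 2. Preliminaries

We work on a finite connected graph with degrees at most $D$ and a marked site $o$. We allow complex potentials with $\operatorname{Im}V\le0$. When it exists, $G=(A+V-E)^{-1}$ is a symmetric matrix. Put
$$\psi=G(\cdot,o),\qquad h=G(o,o).$$
When $V$ is real we write $X$ for $h$.

**Invertibility.** For real potentials with a joint density, $G$ exists almost surely, because the determinant is a nonzero polynomial. For complex potentials, taking the imaginary part of the quadratic form shows that a kernel vector vanishes wherever $\operatorname{Im}V<0$. So $G$ exists for $V$ as soon as it exists for some potential that agrees with $V$ on $\{\operatorname{Im}V=0\}$.

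**Identities.** We use the resolvent identity, its consequence $\partial G(x,y)/\partial V_z=-G(x,z)G(z,y)$, and the Ward identity
$$\operatorname{Im}G(y,y)=\sum_z|\operatorname{Im}V_z|\,|G(y,z)|^2. \tag{1}$$
Let $\Omega$ be a set of sites containing $o$. Multiply $(A+V-E)\psi=\delta_o$ by $\bar\psi$, sum over the complement of $\Omega$, and take imaginary parts. This gives
$$\sum_{z\notin\Omega}|\operatorname{Im}V_z|\,|\psi(z)|^2\le\frac12\sum_{z\in\Omega,\ z'\notin\Omega,\ z\sim z'}\big(|\psi(z)|^2+|\psi(z')|^2\big). \tag{2}$$

**A priori bounds.** By Cramer's rule, $G(y,y)$ as a function of $V_y$ is either zero or of the form $1/(V_y-\Sigma)$. If a real variable $v$ has density at most $M$, then
$$\mathbb E|v-\Sigma|^{-t}\le\frac{(2M)^t}{1-t}\le7M^t\qquad(\Sigma\in\mathbb C,\ 0<t\le\tfrac34). \tag{3}$$
Let $G^{(x)}$ be the Green function with the site $x$ deleted. For $x\ne y$ we have $G(x,y)^2=G(x,x)\big(G(y,y)-G^{(x)}(y,y)\big)$. By Cauchy–Schwarz, independent real potentials with densities at most $M$ therefore satisfy
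$$\mathbb E|G(x,y)|^t\le10M^t\qquad(0<t\le\tfrac34) \tag{4}$$
for all $x,y$. Only the averages over $V_x$ and $V_y$ are used here.

**Möbius coordinates.** For $\zeta$ in the upper half-plane $\mathbb H$, put $\tau=\operatorname{Im}\zeta$ and
$$f_\zeta(z)=\frac{z-\zeta}{z-\bar\zeta}=1-\frac{2i\tau}{z-\bar\zeta},\qquad\text{so that}\qquad 1-|f_\zeta(z)|^2=\frac{4\tau\operatorname{Im}z}{|z-\bar\zeta|^2}.$$
We use the conformal barycentre of Douady and Earle [DE]: *for every atomless probability measure $\nu$ on $\mathbb R$ there is $\zeta\in\mathbb H$ with $\int f_\zeta\,d\nu=0$.*

By the rank-one formula,
$$K(y,z)=G(y,z)-\frac{\psi(y)\psi(z)}{h-\bar\zeta} \tag{5}$$
is the Green function obtained by adding $-1/\bar\zeta$ to $V_o$. Since $\operatorname{Im}(-1/\bar\zeta)<0$, the identity (1) applies to $K$.

## 3. From variance to decay

For a complex random variable $Y$, write $\operatorname{Var}Y=\mathbb E|Y-\mathbb EY|^2$.

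**Lemma 1.** *Let $0<s\le1$, and let $X$ be a real random variable with $\mathbb E|X|^s<\infty$. Let $X'$ be an independent copy of $X$. Let $X''$ be a conditionally independent copy given a $\sigma$-field $\mathcal G$. Then for every $\zeta\in\mathbb H$,*
$$\mathbb E|X-X'|^s-\mathbb E|X-X''|^s\ \ge\ \frac s6\,\tau^s\operatorname{Var}\big(\mathbb E[f_\zeta(X)\mid\mathcal G]\big).$$

*Proof.* We have $|u|^s=c_s\int_0^\infty(1-\cos ku)k^{-1-s}dk$, where $1/c_s\le\frac12+\frac2s\le\frac3s$. Put $\Delta(k)=\mathbb E[e^{ikX}\mid\mathcal G]-\mathbb Ee^{ikX}$. The left side of the claim equals
$$c_s\int_0^\infty\mathbb E|\Delta(k)|^2k^{-1-s}dk .$$
Also $f_\zeta(u)=1-2\tau\int_0^\infty e^{ik(u-\bar\zeta)}dk$. By Cauchy–Schwarz, the variance is at most
$$\Big(4\tau^2\int_0^\infty e^{-2k\tau}k^{1+s}dk\Big)\int_0^\infty\mathbb E|\Delta(k)|^2k^{-1-s}dk .$$
The factor in parentheses is at most $2\tau^{-s}$. ∎

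Now let the potentials be real and independent, with densities at most $M$. Let $S_0\subset\dots\subset S_m$ be sets of sites. Let $X_j$ be obtained from $X=G(o,o)$ by independently resampling all potentials outside $S_j$. Put
$$U_j=\mathbb E|X-X_j|^s .$$

**Lemma 2.** *Let $0<s\le\frac12$. Suppose that $U_j\le(1-\varepsilon_j)U_{j-1}$ with $\varepsilon_j\in[0,1]$ for $1\le j\le m$. Then for every $y\notin S_m$,*
$$\mathbb E|G(o,y)|^{1/2}\le10M^{1/2}\exp\Big(-\frac1{12}\sum_{j=1}^m\varepsilon_j\Big).$$

*Proof.* Put $T=\sum\varepsilon_j$. By (4), $U_0\le20M^s$, so $U_m\le20M^se^{-T}$.

Let $V''$ be obtained by resampling $V_y$ alone. Apply Lemma 1 conditionally on the potentials in $S_m$, with $\mathcal G$ generated by all potentials except $V_y$. Together with the resolvent identity, it gives
$$U_m\ge\mathbb E|X-X''|^s=\mathbb E\big[|V_y-V_y''|^s\,|G(o,y)G''(o,y)|^s\big].$$
By Jensen's inequality, Cauchy–Schwarz and (3),
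$$\big(\mathbb E|G(o,y)|^{s/2}\big)^2\le\mathbb E|G(o,y)G''(o,y)|^{s/2}\le(7M^sU_m)^{1/2}.$$
Hence $\mathbb E|G(o,y)/M|^{s/2}\le4e^{-T/4}$. By (4) we also have $\mathbb E|G(o,y)/M|^{3/4}\le10$. Write $\frac12=\vartheta\frac s2+(1-\vartheta)\frac34$. Then $\vartheta\in[\frac13,\frac12]$, and Hölder's inequality gives the claim. ∎

## 4. Cauchy disorder

In this case the conditional laws are explicit, and the mechanism is easiest to see.

*Proof of Theorem 2.* Take $s=\frac12$ and $M=1/(\pi\lambda)$. Let $S_j$ be the ball of radius $2j$ around $o$, and condition on the potentials in $S_{j-1}$. Let $h$ and $\psi$ be computed with $V_z=b_z-i\lambda$ at every site outside $S_{j-1}$.

For $k\ge0$, the function $e^{ikG(o,o)}$ is bounded and holomorphic when the remaining potentials lie in the lower half-plane. The Poisson formula gives $\mathbb Ee^{ikX}=e^{ikh}$. So $X$ has a Cauchy law with centre $\operatorname{Re}h$ and width $\tau=\operatorname{Im}h$. The conditional value of $U_{j-1}$ is therefore $2\tau^{1/2}$.

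If $\tau=0$, the conditional values of $U_{j-1}$ and $U_j$ both vanish. Otherwise take $\zeta=h$. For $z\in S_j\setminus S_{j-1}$ write
$$V_z=b_z-i\lambda\frac{1+t_z}{1-t_z}.$$
The $t_z$ are independent and uniform on the unit circle.

Let $\Psi$ be the conditional expectation of $f_\zeta(X)$ given the potentials in $S_j$. By the Poisson formula, it equals $f_\zeta(G(o,o))$ with $V_z=b_z-i\lambda$ outside $S_j$. It is thus a bounded holomorphic function of $t$ in the polydisc, with
$$\Psi(0)=0,\qquad|\partial_{t_z}\Psi(0)|=\lambda|\psi(z)|^2/\tau .$$
By (1), and by (2) for the ball of radius $2j-1$,
$$\tau\le\Big(\lambda+\frac D2\Big)\sum_{z\in S_j\setminus S_{j-1}}|\psi(z)|^2 .$$
Parseval's identity and Cauchy–Schwarz now give
$$\operatorname{Var}\Psi\ge\frac{\lambda^2}{\tau^2}\sum_{z\in S_j\setminus S_{j-1}}|\psi(z)|^4\ge\frac{4\lambda^2}{(2\lambda+D)^2N_j}.$$
By Lemma 1, the hypothesis of Lemma 2 holds with $\varepsilon_j=\lambda^2/\big(6(2\lambda+D)^2N_j\big)$. This proves the first claim.

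On a strip, $N_j\le4W$. The bound on $\gamma_W$ follows by the argument for Theorem 1(b) in Section 7. ∎

## 5. Three lemmas on weak absorption

### Absorption forces fluctuations

**Lemma 3.** *Let $\mathcal A$ be a nonempty set of at most $N$ sites, let $b$ be a real potential, and let $0<\eta\le\sigma$. Put $V_y=b_y+g_y-i\eta$ on $\mathcal A$ and $V_y=b_y$ elsewhere, where the $g_y$ are independent $\mathcal N(0,\sigma^2)$ variables. Assume that $G$ exists for one value of $g$, and hence for all. Then for every $\zeta\in\mathbb H$,*
$$\mathbb E|f_\zeta(h)|^2\ge\min\Big\{\frac12,\ \frac{\sigma}{352N\eta}\Big\}.$$

*Proof.* All sums run over $\mathcal A$, and $\partial_y=\partial/\partial g_y$. Put $w=f_\zeta(h)$ and $\phi_y=\psi(y)/(h-\bar\zeta)$, and let $K$ be as in (5). Differentiation and (1) give
$$\partial_yw=-2i\tau\phi_y^2,\qquad \partial_z\phi_y=-K(y,z)\phi_z,\qquad 2\tau\sum_y|\phi_y|^2=\frac{1-|w|^2}{2\eta}. \tag{6}$$

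Applying (1) to $K$ gives $\eta\sum_z|K(y,z)|^2\le\operatorname{Im}K(y,y)$. In particular $|K(y,z)|\le1/\eta$ for $y,z\in\mathcal A$. As a function of $g_y$, the entry $K(y,y)$ is zero or of the form $1/(g_y-\Sigma)$. Hence $\int\operatorname{Im}K(y,y)\,dg_y\le\pi$, and
$$\sum_{y,z}\mathbb E|K(y,z)|^2\le\sqrt{\pi/2}\;\frac N{\sigma\eta}. \tag{7}$$

For $\epsilon>0$ define
$$u_y=\frac{\bar\phi_y^{\,2}}{|\phi_y|^2+\epsilon},\qquad Z=\sum_y\big(\sigma^{-2}g_yu_y-\partial_yu_y\big).$$
By (6),
$$|\partial_zu_y|\le\frac{4|\phi_y|\,|\phi_z|}{|\phi_y|^2+\epsilon}\,|K(y,z)| .$$
So $w$ and $u$ are smooth and bounded, with bounded first derivatives. Moreover, the factors involving $\phi$ cancel in the symmetric product:
$$|\partial_zu_y|\,|\partial_yu_z|\le16|K(y,z)|^2. \tag{8}$$

Gaussian integration by parts gives the standard identities [N, §1.3]
$$\mathbb E[wZ]=\sum_y\mathbb E[u_y\partial_yw],\qquad
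\mathbb E|Z|^2=\sigma^{-2}\sum_y\mathbb E|u_y|^2+\sum_{y,z}\mathbb E\big[\partial_zu_y\,\overline{\partial_yu_z}\big].$$
By (7), (8) and $\eta\le\sigma$, we get $\mathbb E|Z|^2\le22N/(\sigma\eta)$ for every $\epsilon$. By (6), $|\mathbb E[wZ]|$ tends to $(1-\mathbb E|w|^2)/(2\eta)$ as $\epsilon\to0$. Cauchy–Schwarz then yields
$$\big(1-\mathbb E|w|^2\big)^2\le\frac{88N\eta}{\sigma}\,\mathbb E|w|^2 .$$
This implies the claim. ∎

### Absorption screens

Call an edge *active* if both its endpoints lie in $\mathcal A$. Let $d(z)$ be the least number of active edges on a path from $o$ to $z$.

**Lemma 4.** *Let $0<\eta\le1$ and let $k\ge0$ be even. Let $V,V'$ be potentials whose Green functions exist, with $\operatorname{Im}V=\operatorname{Im}V'=-\eta1_{\mathcal A}$. If $V=V'$ on $\{d\le k\}$, then for every $\zeta\in\mathbb H$,*
$$|f_\zeta(h)-f_\zeta(h')|\le\frac D{2\eta}\,e^{-\eta k/(2D)} .$$

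*Proof.* Put
$$\mu_j=\sum_{z\in\mathcal A,\ d(z)=j}|\psi(z)|^2,\qquad J_j=\eta\sum_{i\ge j}\mu_i .$$
By (1), $J_0=\operatorname{Im}h$. Every edge leaving $\{d\le j\}$ is active and joins level $j$ to level $j+1$. So (2) gives
$$J_{j+2}\le J_{j+1}\le\frac D2(\mu_j+\mu_{j+1})=\frac D{2\eta}(J_j-J_{j+2}).$$
It follows that $J_k\le(1+2\eta/D)^{-k/2}J_0\le e^{-\eta k/(2D)}\operatorname{Im}h$. The same holds for $V'$.

Green's formula on $\{d\le k\}$ gives
$$h'-h=\sum_{d(z)\le k<d(z'),\ z\sim z'}\big(\psi'(z)\psi(z')-\psi(z)\psi'(z')\big).$$
By Cauchy–Schwarz,
$$|h'-h|\le\frac D\eta\sqrt{J_kJ_k'}\le\frac D\eta e^{-\eta k/(2D)}\sqrt{\operatorname{Im}h\,\operatorname{Im}h'} .$$
To conclude, use
$$|f_\zeta(h)-f_\zeta(h')|=\frac{2\tau|h-h'|}{|h-\bar\zeta|\,|h'-\bar\zeta|}$$
together with $|h-\bar\zeta|\ge2\sqrt{\tau\operatorname{Im}h}$ and the same bound for $h'$. ∎

### A small imaginary shift can be removed

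**Lemma 5.** *Let $\Phi$ be holomorphic on $\mathbb H$ and continuous on $\mathbb H\cup\mathbb R$, with $|\Phi|\le1$. Let $t$ be a standard normal variable, let $R\ge1$, and let $0<\theta\le1/R$. Then*
$$\mathbb E|\Phi(t+i\theta)|^2\le2\,\mathbb E|\Phi(t)|^2+3Re^{-R^2/2}.$$

*Proof.* Let $P(v)=\theta/(\pi(v^2+\theta^2))$ be the Poisson kernel, and put $\rho(u)=\frac12\min(u^2,R^2)$. Considering $|u|\le R$ and $|u|>R$ separately, we see that
$$\rho(u+v)+\rho(u-v)-2\rho(u)\le\min(v^2,R^2).$$
Therefore $P*\rho-\rho\le2\theta R/\pi<\log2$.

Since $\Phi$ is bounded and holomorphic, $\log|\Phi(u+i\theta)|\le(P*\log|\Phi|)(u)$. Jensen's inequality then gives
$$|\Phi(u+i\theta)|^2e^{-\rho(u)}\le2\,P*\big(|\Phi|^2e^{-\rho}\big)(u).$$
On the right, use $|\Phi(v)|^2e^{-\rho(v)}\le|\Phi(v)|^2e^{-v^2/2}+e^{-R^2/2}$. Integrating over $|u|\le R$, we obtain
$$\mathbb E\big[|\Phi(t+i\theta)|^2;\,|t|\le R\big]\le2\,\mathbb E|\Phi(t)|^2+\frac{4R}{\sqrt{2\pi}}e^{-R^2/2}.$$
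Finally, $\mathbb P(|t|\ge R)\le e^{-R^2/2}$. ∎

## 6. The variance produced by one block

From now on we assume (H) and $0<\lambda\le1$, and we work in a box $\Lambda\ni o$. Constants $c,C$ depend only on $p,\alpha,D$. Put
$$\mathcal L=\log(3W/\lambda)\ge1,\qquad M=\|p\|_\infty/\lambda .$$

For $n\ge o_1$, call the potentials in columns $\le n$ the *past*. Let $\mathbb E_n$ denote expectation with the past fixed. We discard the null set of pasts for which $E$ is an eigenvalue of $H_\Lambda$ restricted to those columns. Every determinant used below is then a nonzero polynomial in the remaining potentials.

**Proposition 6.** *There are an integer $\ell\le C\lambda^{-2}W\mathcal L^4$ and a number $\delta\ge c\lambda W^{-1}\mathcal L^{-3/2}$ with the following property. If $n\ge o_1$ and $\Lambda$ contains column $n+\ell+1$, then for almost every past and every $\zeta\in\mathbb H$,*
$$\mathbb E_n\big|\mathbb E_{n+\ell}f_\zeta(X)\big|^2\ge\delta .$$

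*Proof.* **Step 1: parameters.** Put $\kappa=(4D)^{-8}$ and $p_r(v)=\inf_{|u|<r}p(v+u)$. By (H), $p_r\uparrow p$ almost everywhere as $r\downarrow0$. Fix $r\in(0,1]$ with $\int p_r\ge1-\kappa$.

For a constant $C_0\ge12$ to be chosen in Step 6, set
$$R=\sqrt{C_0\mathcal L},\qquad\sigma=\lambda r/R .$$
Let $\ell$ be the least multiple of $4$ with $\ell\ge16D^2R^6W/\sigma^2$, and set
$$N=W\ell,\qquad\eta=\frac{4DR^2}{\ell},\qquad\delta_0=\frac{\sigma}{352N\eta}=\frac{\lambda r}{1408DR^3W}.$$
Then
$$\frac{\eta\sqrt N}\sigma\le\frac1R,\qquad\eta\le\sigma\le1,\qquad\ell\le\frac{17D^2R^8W}{(\lambda r)^2}. \tag{9}$$

The *block* consists of columns $n+1,\dots,n+\ell$. Call the potentials to its right the *future*. With the past fixed, $\Psi=\mathbb E_{n+\ell}f_\zeta(X)$ is a function of the block potential. It is defined Lebesgue-almost everywhere on $\mathbb R^N$, and $|\Psi|\le1$.

**Step 2: extracting a Gaussian component.** For every probability measure $\beta$ on $(-r,r)$ we have $p_r*\beta\le p$. Take $\beta$ to be $\mathcal N(0,r^2/R^2)$ conditioned on $(-r,r)$. The decomposition $p=p_r*\beta+(p-p_r*\beta)$ lets us realize the block potentials, independently over sites, as
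$$V_y=b_y+a_y\tilde g_y .$$
Here $a_y\in\{0,1\}$ and $\mathbb P(a_y=0)\le\kappa$. The variable $b_y$ has a density given $a_y$. The variable $\tilde g_y$ is independent of $(a_y,b_y)$, and its law is $\mathcal N(0,\sigma^2)$ conditioned on $|\tilde g_y|<R\sigma$.

Replace each $\tilde g_y$ by an unconditioned $g_y\sim\mathcal N(0,\sigma^2)$. This changes the joint law by at most $Ne^{-R^2/2}$ in total variation. Hence
$$\mathbb E_n|\Psi(V)|^2\ge\mathbb E|\Psi(b+ag)|^2-Ne^{-R^2/2}. \tag{10}$$

**Step 3: a percolation estimate.** Let $\mathcal A$ be the set of block sites with $a_y=1$. Consider self-avoiding paths of $\ell$ vertices that lie in the block and start in column $n+1$. Call $a$ *good* if each such path has more than $\ell/2$ active edges.

A path violating this condition has at least $\ell/8$ vertices outside $\mathcal A$. So $a$ fails to be good with probability at most
$$WD^\ell2^\ell\kappa^{\ell/8}=W2^{-\ell}\le\tfrac12 .$$
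Every self-avoiding path from $o$ to the right of the block contains one of the paths just considered. Thus, if $a$ is good, then $d(z)>\ell/2$ at every site $z$ to the right of the block.

**Step 4: adding absorption.** Fix $(a,b)$ with $a$ good. Let $w=f_\zeta(h)$ be computed with block potential $b+ag-i\eta a$. Outside a null set of $(a,b)$, the invertibility remark in Section 2 shows that $w$ is defined for almost every future and all $g$. Let $\widehat\Psi(g)$ be the average of $w$ over the future.

By Lemma 4 with $k=\ell/2$, changing the future changes $w$ by at most $\frac D{2\eta}e^{-R^2}\le\ell e^{-R^2}$. Hence $|\widehat\Psi-w|\le\ell e^{-R^2}$. Lemma 3, applied with one fixed future, gives
$$\mathbb E_g|\widehat\Psi(g)|^2\ge\delta_0-2\ell e^{-R^2}. \tag{11}$$

**Step 5: removing absorption.** Let $\mathbf e=a/\sqrt{|\mathcal A|}$, a unit vector. Write $ag=g^\perp-\sigma t\mathbf e$, where $t$ is standard normal and independent of $g^\perp\perp\mathbf e$.

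For fixed $g^\perp$, let $\Phi(z)$ be the average over the future of $f_\zeta(h)$, computed with block potential $b+g^\perp-\sigma z\mathbf e$. The integrand is a rational function of $z$, bounded by $1$ on $\mathbb H$. By dominated convergence, $\Phi$ satisfies the hypotheses of Lemma 5.

Almost surely $\Phi(t)=\Psi(b+ag)$. Also $\Phi(t+i\theta)=\widehat\Psi(g)$ for $\theta=\eta\sqrt{|\mathcal A|}/\sigma$, and $\theta\le1/R$ by (9). Apply Lemma 5, average over $g^\perp$, and use (11). This gives
$$\mathbb E_g|\Psi(b+ag)|^2\ge\tfrac12\big(\delta_0-2\ell e^{-R^2}-3Re^{-R^2/2}\big).$$

**Step 6: conclusion.** Combine the last bound with Step 3 and (10). Since $R\le\ell\le N$,
$$\mathbb E_n|\Psi(V)|^2\ge\tfrac14\delta_0-3Ne^{-R^2/2}.$$
By (9) and $C_0\ge12$,
$$\frac{3Ne^{-R^2/2}}{\delta_0}\le C(D,r)\,R^{11}(W/\lambda)^3e^{-R^2/2}\le C(D,r)\,R^{11}e^{-R^2/4}.$$
As $R^2\ge C_0$, this is at most $\frac18$ once $C_0$ is large in terms of $D$ and $r$. The proposition follows with $\delta=\delta_0/8$. ∎

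## 7. Proof of Theorem 1

Lemma 1 gives a gain proportional to $\tau^s$. To iterate it, we must compare $\tau^s$ with the spread of the conditional law. Set
$$s=\frac{\alpha}{4\mathcal L}.$$

**Lemma 7.** *Let $n\ge o_1$, and suppose that $\Lambda$ contains column $n+1$. Fix the past, and let $X'$ be obtained by resampling all other potentials. If $\mathbb E_nf_\zeta(X)=0$, then $\mathbb E_n|X-X'|^s\le C\tau^s$.*

*Proof.* Let $S$ be column $n+1$. Eliminate the columns to its right by a Schur complement. The restriction of $G$ to columns $\le n+1$ then depends on the random potentials only through the $S\times S$ matrix
$$Y=V|_S-G^+ .$$
Here $G^+$ is the first diagonal block of the Green function of columns $\ge n+2$. It is zero if there are no such columns.

Let $\psi_S$ and $G_S$ be the restrictions of $\psi$ and $G$ to $S$, and let primes refer to the resampled potential. The resolvent identity gives
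$$X'-X=\psi_S^{\mathsf T}(Y-Y')\psi_S',\qquad\psi_S'=\psi_S+G_S'(Y-Y')\psi_S .$$
By (5),
$$\|\psi_S\|^2=|X-\bar\zeta|\sum_{y\in S}|G(y,y)-K(y,y)| .$$
Define
$$Q=1+\|Y-Y'\|+\|G'_S\|+\sum_{y\in S}|G(y,y)-K(y,y)| .$$
The three identities imply $|X'-X|\le Q^4|X-\bar\zeta|$, and hence
$$|X'-\bar\zeta|\le2Q^4|X-\bar\zeta| . \tag{12}$$

Bound each matrix norm in $Q$ by the sum of the absolute values of the entries. Then (3), (4) and (H) give $\mathbb E_nQ^\alpha\le CW^2\lambda^{-\alpha}$. By Jensen's inequality,
$$\mathbb E_nQ^{4s}\le(CW^2\lambda^{-\alpha})^{1/\mathcal L}\le C .$$

The real part of the equation $\mathbb E_nf_\zeta(X)=0$ reads $\mathbb E_n\big[\tau^2/|X-\bar\zeta|^2\big]=\frac12$. Using the independence of $X$ and $X'$, then (12), and then $|X-\bar\zeta|\ge\tau$, we get
$$\tfrac12\,\mathbb E_n|X'-\bar\zeta|^s=\mathbb E_n\frac{\tau^2|X'-\bar\zeta|^s}{|X-\bar\zeta|^2}\le2\tau^s\,\mathbb E_nQ^{4s}\le C\tau^s .$$
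Finally, $|X-X'|^s\le|X-\bar\zeta|^s+|X'-\bar\zeta|^s$. ∎

**Proof of (a).** By symmetry and (4), we may assume $x_1<y_1$. Take $o=x$, and let $S_j$ consist of the columns $\le o_1+j\ell$. Let $m$ be the largest integer with $y\notin S_m$, so that $m\ge(y_1-x_1)/\ell-1$.

Fix $1\le j\le m$, put $n=o_1+(j-1)\ell$, and fix the past. As a function of the other potentials, $X$ is rational. So it is either constant or has an atomless law.

In the first case, the conditional values of $U_{j-1}$ and $U_j$ both vanish. In the second case, let $\zeta$ be the conformal barycentre of the law of $X$. Then $\mathbb E_{n+\ell}f_\zeta(X)$ is centred, so by Proposition 6 its variance is at least $\delta$. Lemmas 1 and 7 give
$$\mathbb E_n|X-X_{j-1}|^s-\mathbb E_n|X-X_j|^s\ge\frac s6\tau^s\delta\ge cs\delta\;\mathbb E_n|X-X_{j-1}|^s .$$
Averaging over the past yields $U_j\le(1-cs\delta)U_{j-1}$. Lemma 2 now proves (a), because
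$$\frac{s\delta}{\ell}\ge c\,\lambda^3W^{-2}\mathcal L^{-13/2}.$$

**Proof of (b).** Take $\Lambda=[1,L]\times\Gamma$, and let $G_{1L}$ be the block of $G_\Lambda$ between columns $1$ and $L$. By (a), Markov's inequality and the Borel–Cantelli lemma, almost surely
$$\limsup_{L\to\infty}L^{-1}\log\|G_{1L}\|\le-2/\xi .$$

For $v\in\mathbb R^W$, let $(u_n)$ solve $Hu=Eu$ with $u_0=0$ and $u_1=v$. Restricting the equation to $\Lambda$ gives $v=-G_{1L}u_{L+1}$. So $T_L\cdots T_1$ expands every vector of a $W$-dimensional subspace by a factor at least $\|G_{1L}\|^{-1}$. By the min–max principle, $s_W(T_L\cdots T_1)\ge\|G_{1L}\|^{-1}$. Hence $\gamma_W(E)\ge2/\xi$.

**Proof of (c).** Fix all potentials except $V_x$, and let $H^{(x)}$ be $H_\Lambda$ with $x$ deleted. By the Schur formula,
$$G(y,x)=\frac{\chi(E)}{V_x-\Sigma(E)},\qquad \Sigma(E)=E+\big\langle A\delta_x,(H^{(x)}-E)^{-1}A\delta_x\big\rangle .$$
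Here $\chi=G(y,x)/G(x,x)$ does not depend on $V_x$.

The eigenvalues with $P_E\delta_x\ne0$ are the roots of $\Sigma(E)=V_x$. At these roots, taking residues gives $P_E(x,x)=1/\Sigma'(E)$ and $P_E(x,y)=\chi(E)P_E(x,x)$. Put
$$F_q=\sum_{E\in I}P_E(x,x)|\chi(E)|^q ,$$
where the sum is over these roots. We must bound $\mathbb EF_1$.

We have $F_2\le\sum_EP_E(y,y)=1$. Take $q=\alpha/2$. Hölder's inequality gives $F_1\le F_q^{1/(2-q)}$. The change of variables $V_x=\Sigma(E)$ gives
$$\mathbb EF_q\le M\int_I\mathbb E|\chi(E)|^q\,dE .$$
By (4) and (H), $\mathbb E|V_x-\Sigma(E)|^\alpha\le C_I\lambda^{-\alpha}$ for $E\in I$. So Cauchy–Schwarz and (a) give
$$\mathbb E|\chi(E)|^q\le\big(\mathbb E|G(x,y)|^\alpha\big)^{1/2}\big(\mathbb E|V_x-\Sigma(E)|^\alpha\big)^{1/2}\le C_I\lambda^{-\alpha}e^{-\alpha|x_1-y_1|/\xi}.$$
Since $(1+\alpha)/(2-q)\le1$, Jensen's inequality yields
$$\mathbb EF_1\le C_I\lambda^{-1}e^{-\alpha|x_1-y_1|/(2\xi)} .$$
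Enlarging the constant in $\xi$ completes the proof. ∎

## References

[AM] M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, *Comm. Math. Phys.* 157 (1993).

[ASFH] M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, *Comm. Math. Phys.* 224 (2001).

[B] J. Bourgain, A lower bound for the Lyapounov exponents of the random Schrödinger operator on a strip, *J. Stat. Phys.* 153 (2013).

[BGV1] I. Binder, M. Goldstein, M. Voda, On fluctuations and localization length for the Anderson model on a strip, *J. Spectr. Theory* 5 (2015).

[BGV2] I. Binder, M. Goldstein, M. Voda, On the sum of the non-negative Lyapunov exponents for some cocycles related to the Anderson model, arXiv:1408.0538.

[CT] J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, *Comm. Math. Phys.* 34 (1973).

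[D1] R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.

[D2] R. Drogin, Quantitative Furstenberg theory for large random matrices, arXiv:2608.22543.

[DE] A. Douady, C. Earle, Conformally natural extension of homeomorphisms of the circle, *Acta Math.* 157 (1986).

[GM] I. Goldsheid, G. Margulis, Lyapunov indices of a product of random matrices, *Russian Math. Surveys* 44 (1989).

[KLS] A. Klein, J. Lacroix, A. Speis, Localization for the Anderson model on a strip with singular potentials, *J. Funct. Anal.* 94 (1990).

[L] P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian, *J. Phys. C* 2 (1969).

[N] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.

[O] OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.

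[Sa] C. Sabot, On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential, arXiv:2611.27863.

[SB1] H. Schulz-Baldes, Perturbation theory for Lyapunov exponents of an Anderson model on a strip, *Geom. Funct. Anal.* 14 (2004).

[SB2] H. Schulz-Baldes, Lyapunov exponents at anomalies of SL(2,ℝ)-actions, *Oper. Theory Adv. Appl.* 174 (2007).

[Sc] J. Schenker, Eigenvector localization for random band matrices with power law band width, *Comm. Math. Phys.* 290 (2009).

[T] D. Thouless, Maximum metallic resistance in thin wires, *Phys. Rev. Lett.* 39 (1977).

[Y] J. Yin, The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume, arXiv:2611.09776.
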